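\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[text={6in,8.5in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\V{\mathbb{V}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Conf{\mathcal{C}}
\def\D{\mathcal{D}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\def\eps{\varepsilon}
\def\del{\partial}
\def\su{\operatorname{SU}}
\def\ind{\operatorname{ind}}
\def\ad{\operatorname{ad}}
\def\ph{\operatorname{ph}}
\def\ks{\operatorname{ks}}
\def\cs{\operatorname{cs}}
\def\pt{\operatorname{pt}}

\begin{document}

\title[Rokhlin's theorem for quasiconformal four-manifolds]{SU(3) instantons and Rokhlin's theorem for quasiconformal four-manifolds}
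\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a closed spin $4$-manifold has a quasiconformal structure, for example a Lipschitz structure, then its signature is divisible by $16$. Thus the Kirby-Siebenmann invariant of a spin $4$-manifold obstructs these structures, which exist on all manifolds of every other dimension. As an application, the Rokhlin invariant of a homology $3$-sphere is preserved by quasiconformal homology cobordisms. The proof builds a smooth spin $4$-manifold with the same signature out of charge one $\su(3)$ instantons on a flat bundle of quasiconformal $4$-spheres.
\end{abstract}

\maketitle

\section{Introduction}

A topological manifold of dimension $\geq 5$ need not carry any combinatorial structure. Kirby and Siebenmann \cite{KS} found that a class $\ks(M) \in H^4(M;\Z/2)$ obstructs piecewise linear structures. Manolescu \cite{Manolescu}, completing a program of Galewski-Stern and Matumoto, showed that even simplicial triangulations can fail to exist. Both results go back to one four-dimensional fact, Rokhlin's theorem \cite{Rokhlin}: the signature of a closed, smooth, spin $4$-manifold is divisible by $16$.

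There are two weaker structures that still allow one to do analysis. A manifold is \emph{Lipschitz}, or \emph{quasiconformal}, if it is given an atlas whose transition maps are locally bi-Lipschitz, or locally quasiconformal. Here a homeomorphism $g$ between domains in $\R^n$ is quasiconformal if it lies in $W^{1,n}_{\mathrm{loc}}$ and $|Dg|^n \leq C\,|\det Dg|$ almost everywhere. Lipschitz manifolds are quasiconformal. Sullivan \cite{SullivanHyp} proved that every manifold of dimension $n\neq 4$ has both structures. In high dimensions, therefore, they are blind to the Kirby-Siebenmann class.

In dimension four, Donaldson and Sullivan \cite{DS} extended Yang-Mills theory to quasiconformal manifolds. They deduced that certain manifolds with definite intersection form have no quasiconformal structure. Their obstruction is lost after taking connected sums with copies of $S^2\times S^2$. To our knowledge, it has remained open whether the older and stable obstruction, that of Rokhlin, holds for quasiconformal or even for Lipschitz manifolds; compare Sullivan's essay \cite{SullivanR}. The usual proofs rely on the tangent bundle, the Dirac operator or a handle decomposition, and none of these is available.

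We call a topological manifold \emph{spin} if it is oriented and $w_2=0$. Our main result is:

\begin{theorem}\label{thm:main}
If $X$ is a closed, spin, quasiconformal $4$-manifold, then its signature $\sigma(X)$ is divisible by $16$.
\end{theorem}

A closed, connected, spin $4$-manifold satisfies $\ks(X) \equiv \sigma(X)/8 \pmod 2$. Moreover, $\ks(X)=0$ if and only if $X\,\#\,k(S^2\times S^2)$ is smoothable for some $k$; see \cite[8.6 and 10.2]{FQ}. Hence:

\begin{corollary}\label{cor:stable}
For a closed, connected, spin topological $4$-manifold $X$, the following are equivalent:
\begin{enumerate}
\item $\ks(X)=0$;
\item $X\,\#\,k(S^2\times S^2)$ has a smooth structure for some $k$;
\item $X\,\#\,k(S^2\times S^2)$ has a Lipschitz structure for some $k$;
\item $X\,\#\,k(S^2\times S^2)$ has a quasiconformal structure for some $k$.
\end{enumerate}
In particular, no connected sum of Freedman's $E_8$-manifold with copies of $S^2 \times S^2$ has a quasiconformal structure.
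\end{corollary}

The next consequence concerns the Rokhlin invariant $\mu$ of spin $3$-manifolds. By a quasiconformal $4$-manifold with boundary $Y$ we mean one whose structure agrees, on a collar, with the smooth structure of $[0,1)\times Y$.

\begin{corollary}\label{cor:mu}
If $W$ is a compact quasiconformal $4$-manifold with a spin structure, and its boundary is $(Y,\mathfrak{s})$, then $\mu(Y,\mathfrak{s}) \equiv \sigma(W)/8 \pmod {2\Z}$. In particular, a homology sphere of Rokhlin invariant one bounds no acyclic quasiconformal $4$-manifold.
\end{corollary}

There is also a statement about maps. A homeomorphism $h\colon X_0\to X_1$ of smooth $4$-manifolds has a Casson-Sullivan invariant $\cs(h)\in H^3(X_0;\Z/2)$. This is the Kirby-Siebenmann difference class of the two smooth structures on $X_0$; see \cite{KS, GOP}.

\begin{corollary}\label{cor:cs}
Let $h\colon X_0\to X_1$ be a quasiconformal homeomorphism of closed, oriented, smooth $4$-manifolds. Then $\cs(h)$ evaluates to zero on $H_3(X_0;\Z)$. If $H_1(X_0;\Z)$ has no $2$-torsion, then $\cs(h)=0$.
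\end{corollary}

Let us explain where the proof comes from. Its starting point is Donaldson's collar theorem \cite{Donaldson}, which recovers a smooth $4$-manifold $X$ as a cross-section of the end of a moduli space of charge one instantons. Such moduli spaces are differentiable manifolds even when $X$ is only quasiconformal \cite{DS}. No collar theorem is known in that case. Still, one can hope that a cross-section is a smooth spin manifold $Q$ with the same signature as $X$, and then apply Rokhlin's theorem to $Q$.

For the gauge group $\su(2)$ this plan fails. The index theorem expresses $\sigma(Q)$ in terms of $\sigma(X)$, $\chi(X)$ and a Chern number of the universal bundle, and we have no control over the last term. Our main observation is that \emph{for $\su(3)$ the unknown term and the Euler characteristic both cancel} (Proposition~\ref{prop:key}). The price is that charge one $\su(3)$ instantons can be reducible. We remove their stabilizers by passing to a circle bundle, which exists because $X$ is spin. In the smooth case it comes from the determinant line of the Dirac operator; a related use of that line appears in \cite{AMR}.

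The second ingredient lets us work only with instantons on $S^4$, where no gluing theorem is needed. We spread the local structure of $X$ over a flat bundle of $4$-spheres with quasiconformal holonomy. This step follows the ideas of Mather \cite{Mather} and Thurston \cite{Thurston} on the homology of homeomorphism groups.

The analysis of the anti-self-duality equation for measurable conformal structures is due to Donaldson and Sullivan, and the linear theory goes back to Teleman \cite{Teleman}. We need it in families and for $\su(3)$, so we include proofs. We use logarithmic Orlicz spaces, familiar from geometric function theory \cite{IM}, in place of the Banach spaces of \cite{DS}.

We do not prove that quasiconformal $4$-manifolds are smoothable, and our argument does not determine the Kirby-Siebenmann invariant of the non-spin ones. See Section~\ref{sec:further}.

\section{Flat sphere bundles}\label{sec:flat}

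In this section we attach a flat bundle of spheres to a quasiconformal manifold, and record two of its topological properties. Until the end of the proof of Theorem~\ref{thm:main}, we fix a closed, connected, spin, quasiconformal $4$-manifold $X$. We write $\omega\in H^4(X;\Z)$ for the positive generator.

\subsection{The quasiconformal group}
Let $\Gamma$ be the group of orientation-preserving quasiconformal homeomorphisms of $S^4$, with the discrete topology. Let $\Gamma_c$ be the subgroup of elements with compact support in a fixed open round ball, which we identify with the unit ball in $\R^4$.

\begin{lemma}\label{lem:acyclic}
The group $\Gamma_c$ is acyclic.
\end{lemma}

\begin{proof}
We use Mather's argument \cite{Mather}, in the form given by Berrick \cite{Berrick}. It says that a group $G$ is acyclic if, for every finitely generated subgroup $H$, there are a homomorphism $\varphi\colon H\to G$ and an element $u \in G$ with
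$$g=u^{-1}\varphi(g)\,u\,\varphi(g)^{-1} \quad\text{for all } g\in H.$$
After conjugating $H \subset \Gamma_c$ by a diffeomorphism, we may assume that it is supported in the shell $\{1/4<|x|<1/2\}$. Let $u\in\Gamma_c$ be a diffeomorphism with $u(x)=x/2$ for $|x|\leq 1/2$. Set $\varphi(g)=\prod_{n\geq 1}u^ngu^{-n}$. The factors have disjoint supports, which shrink to the origin, and they have the same dilatation as $g$. Since points are removable for quasiconformal maps, $\varphi(g)$ lies in $\Gamma_c$. The required identity is immediate.
\end{proof}

A \emph{standard ball} $D\subset X$ is the preimage of a closed round ball under a chart. Let $\mathcal{E}(D)$ be the set of germs along $D$ of orientation-preserving quasiconformal embeddings into $S^4$. Gehring's Schoenflies theorem \cite{GehringExt} states that a quasiconformal embedding of an open round ball into $S^4$, once restricted to a smaller concentric ball, extends to a quasiconformal homeomorphism of $S^4$. Thus $\Gamma$ acts transitively on $\mathcal{E}(D)$, with stabilizer isomorphic to $\Gamma_c$. By Lemma~\ref{lem:acyclic},
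\begin{equation}\label{eq:acyclic}
E\Gamma\times_\Gamma \mathcal{E}(D) \ \text{ is an acyclic space.}
\end{equation}

\subsection{Construction of the bundle}
Embed $X$ topologically in some $\R^N$. Choose a compact, connected, smooth $N$-dimensional neighborhood $O$ of $X$ that admits a retraction $r\colon O\to X$. By a \emph{flat sphere bundle} we mean an $S^4$-bundle with locally constant transition functions in $\Gamma$.

\begin{proposition}\label{prop:flat}
There exist a compact, connected, stably parallelizable smooth $N$-manifold $B$, a map $\pi\colon (B,\del B)\to(O,\del O)$ of degree one, and a flat sphere bundle $\Sigma\to B$, with the following property. Set $f=r\circ\pi \colon B \to X$. Then an open neighborhood $U\subset B\times X$ of the graph of $f$ embeds in $\Sigma$ over $B$. In flat trivializations, the embedding is locally of the form $(b,y)\mapsto(b,\phi(y))$, with $\phi$ quasiconformal and orientation-preserving.
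\end{proposition}

\begin{proof}
Choose $\eps_0>\eps_1>\dots>\eps_{N+1}>0$ such that every subset of $X$ of diameter at most $3\eps_{k+1}$ lies in the interior of a standard ball of diameter less than $\eps_k$. Triangulate $(O,\del O)$ so that $r(\tau)$ has diameter less than $\eps_{N+1}$ for each simplex $\tau$. If $\tau$ has dimension $k$, pick a standard ball $D_\tau$ of diameter less than $\eps_k$ whose interior contains the $\eps_{k+1}$-neighborhood of $r(\tau)$. Then $D_\tau\subset D_{\tau'}$ whenever $\tau'$ is a face of $\tau$.

Let $\mathcal{P}$ be the poset of pairs $(\tau,\phi)$ with $\phi\in\mathcal{E}(D_\tau)$. We declare $(\tau',\phi')\leq(\tau,\phi)$ if $\tau'$ is a face of $\tau$ and $\phi$ is the restriction of $\phi'$. Forgetting $\phi$, and using the barycentric subdivision of $O$, we get a map
$$ Z=E\Gamma\times_\Gamma|\mathcal{P}|\longrightarrow O.$$
Over the interior of the barycentric simplex $\tau_0<\dots<\tau_k$ this is a product, with fiber $E\Gamma\times_\Gamma\mathcal{E}(D_{\tau_0})$. Let $\del Z$ be the preimage of $\del O$. By \eqref{eq:acyclic} and induction over skeleta, $(Z,\del Z)\to(O,\del O)$ is a homology equivalence. It is therefore an isomorphism on framed bordism. Lifting the class of $O$, we obtain a stably framed manifold with a map $(B,\del B)\to(Z,\del Z)$. Since $Z$ is connected, we may take $B$ to be connected. Let $\pi$ be the resulting map to $O$.

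The map to $Z$ provides a principal $\Gamma$-bundle $B'\to B$ and an equivariant map $B'\to|\mathcal{P}|$. Set
$$\Sigma=B'\times_\Gamma S^4,\qquad U=\{(b,y) \mid |y-f(b)|<\eps_{N+1}\}.$$
Suppose that a lift $b'$ of $b$ maps to the open star of a vertex $(\tau,\phi)$. Then $\pi(b)$ lies in a simplex having $\tau$ as a face, so $D_\tau$ contains the fiber of $U$ over $b$. We send $(b,y)$ to $[b',\phi(y)]$. This is independent of the vertex by the definition of the order, and independent of $b'$ by equivariance.
\end{proof}

From now on we view $U$ as an open subset of both $B\times X$ and $\Sigma$. The graph of $f$ becomes a section $s$ of $\Sigma$. For a space $P$ over $B$ we write $\Sigma_P$ and $U_P$ for the pull-backs, and we keep the name $f$ for the composition $P\to B\to X$. We denote the generator of the top cohomology of a sphere by $\iota$.

\begin{lemma}\label{lem:kappa}
There is a map $\kappa\colon\Sigma\to S^N$, equal to the basepoint near $\del\Sigma$, such that
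$$f_*\bigl([\Sigma,\del\Sigma]\cap\kappa^*\iota\bigr)=\pm[X].$$
\end{lemma}

\begin{proof}
Consider the map $(b,y)\mapsto y-\pi(b)$ from $B\times X$ to $\R^N$, and collapse the complement of a small ball around the origin. If the ball is small enough, the support of the resulting map to $S^N$ lies in $U$ and misses $\del B\times X$. We can thus regard it as a map $\kappa$ on $\Sigma$, and compute the cap product in $B\times X$. Since $\pi$ has degree one, we may push the computation forward to $O\times X$. There the cap product is the class of the diagonal copy of $X$, up to sign.
\end{proof}

\subsection{Transplanting bundles}\label{sec:transplant}
Let $P$ be a CW complex over $B$. Let $\E$ be an $\su(3)$-bundle on $\Sigma_P$ of \emph{charge one}, meaning that $c_2(\E)$ evaluates to $1$ on each fiber. The complement of $s$ in $\Sigma_P$ is a bundle with fiber $\R^4$. On this complement, $\E$ is therefore isomorphic to the pull-back of an $\su(3)$-bundle $W$ on $P$. We define a bundle $\E'$ on $P\times X$ to be $\E$ on $U_P$, and $W$ away from the graph of $f$.

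Let $\Delta$ be the Thom class of the graph, viewed either on $\Sigma_P$ or on $P\times X$. On $P \times X$ it is pulled back from the diagonal class of $X\times X$, so
\begin{equation}\label{eq:delta}
\Delta/[X]=1,\qquad \Delta^2/[X]=\chi(X)f^*\omega,\qquad \Delta|_{P\times\pt}=f^*\omega.
\end{equation}
Set $w=c_2(W)$. The Thom isomorphism and the charge one condition give
\begin{equation}\label{eq:c2}
c_2(\E)=\Delta+w,\qquad c_2(\E')=\Delta+w.
\end{equation}

\begin{lemma}\label{lem:c3}
The integral of $c_3(\E)$ along the fibers is divisible by two in $H^2(P;\Z)$.
\end{lemma}

\begin{proof}
Since $c_1=0$, Wu's formula gives $c_3\equiv\operatorname{Sq}^2c_2 \pmod 2$. We have $\operatorname{Sq}^2\Delta=f^*w_2(X)\,\Delta=0$. By \eqref{eq:c2}, the reduction of $c_3(\E)$ is thus pulled back from $P$, and its integral vanishes.
\end{proof}

\section{Index theory}\label{sec:index}

In this section we define the index of the anti-self-duality operator for families of bundles over $X$, and over the fibers of $\Sigma$. We then compute it for the adjoint of a charge one $\su(3)$-bundle.

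\subsection{Function spaces}
For $p=2,4$, let $\LL^p$ be the Orlicz space defined by the condition $\int|\eta|^p\log^8(2+|\eta|)<\infty$. Let $W^1\LL^p$ be the corresponding first order Sobolev space. On $S^4$, or on a ball, these spaces have the following standard properties; see \cite[Chapter 8]{AF} and \cite{BS}.
\begin{itemize}
\item They are separable and reflexive, and smooth functions are dense. We have $L^{p+\eps}\subset\LL^p\subset L^p$, and multiplication $\LL^4\times\LL^4\to\LL^2$ is bounded.
\item A linear operator bounded on $L^{p-\eps}$ and on $L^{p+\eps}$ is bounded on $\LL^p$. In particular, the usual elliptic estimates hold.
\item The embeddings $W^1\LL^4\to C^0$ and $W^1\LL^2\to\LL^4$ are compact. (The Sobolev conjugate of $t^2\log^8t$ is $t^4\log^{16}t$.)
\end{itemize}

\begin{lemma}\label{lem:invariant}
Pull-back by a quasiconformal map is locally bounded on $1$-forms in $\LL^4$ and on $2$-forms in $\LL^2$.
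\end{lemma}

\begin{proof}
Let $g$ be the map and $J$ the absolute value of its Jacobian. For a $j$-form $\eta$, set $e=|\eta|^{4/j}$. Then $|g^*\eta|^{4/j}\leq C(e\circ g)J$. After a change of variables, we need to bound $\int e\log^8(2+eI)$, where $I=J\circ g^{-1}$. By Gehring's theorem \cite{GehringLp}, $J^{1+\eps}$ is locally integrable for some $\eps>0$; that is, $I^\eps$ is locally integrable. Comparing $e$ with $(2+I)^{\eps/2}$ shows that
$$e\log^8(2+eI)\leq C\bigl(e\log^8(2+e)+(2+I)^\eps\bigr),$$
and the claim follows.
\end{proof}

On a closed, oriented quasiconformal $4$-manifold $M$ we can now define Banach spaces of forms:
$$\Omega^0=\{\xi\in C^0\mid d\xi\in\LL^4\},\qquad \Omega^1=\{a\in\LL^4\mid da\in\LL^2\},\qquad \Omega^2=\LL^2.$$
The operator $d$ commutes with changes of charts, as one sees by approximating with smooth forms. The space $\Omega^0$ is a Banach algebra acting on the other two. It is dense and closed under inversion in $C^0(M)$.

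A \emph{conformal structure} on $M$ is a measurable conformal class of metrics that is represented in charts by locally bounded matrices with locally bounded inverses. It determines the subspace $\Omega^+\subset\Omega^2$ of self-dual forms and the operator $d^+$. Conformal structures can be patched with partitions of unity, by adding representatives that have the same volume form. We topologize them with the $L^\infty$ norm.

The next two results are those of \cite{DS}, transferred to our spaces.

\begin{lemma}\label{lem:sphere}
Fix a conformal structure on $S^4$. Let $d^*$ be the adjoint of $d$ for the round metric, and let $L^p_0$ denote the functions of mean zero. Then
$$d^*\oplus d^+\colon W^{1,p}(\Lambda^1)\to L^p_0\oplus L^p(\Lambda^+)$$
is invertible for $p$ close to $2$. The range of $p$ and the norm of the inverse depend only on the bound for the conformal structure. The operator is also invertible with $\LL^2$ in place of $L^p$.
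\end{lemma}

\begin{proof}
Use the subscript $0$ for the round metric. The new anti-self-dual forms are the graph of a map $m\colon\Lambda^-_0\to\Lambda^+_0$ with $\|m\|_\infty<1$. We thus need to invert $d_0^+-m\,d_0^-$ on coclosed forms. The operator $d_0^-(d_0^+)^{-1}$ is an isometry on $L^2$ and is bounded on $L^p$ for $1<p<\infty$. By the Riesz-Thorin theorem, its norm on $L^p$ is less than $\|m\|_\infty^{-1}$ for $p$ near $2$. A Neumann series gives the inverse. The last claim follows by interpolation.
\end{proof}

\begin{lemma}\label{lem:hodge}
The cohomology groups of the complex $\Omega^0\xrightarrow{d}\Omega^1\xrightarrow{d^+}\Omega^+$ on $M$ have dimensions $b_0(M)$, $b_1(M)$ and $b^+(M)$.
\end{lemma}

\begin{proof}
The Poincar\'e lemma and partitions of unity give the de Rham theorem in degrees at most $2$. This holds for our spaces, and also for their analogues with $L^4$ and $L^2$ in place of $\LL^4$ and $\LL^2$. The wedge product induces the intersection form; see \cite{DS,CST}. Since $\int da\wedge da=0$, we have $\|d^+a\|_{L^2}=\|d^-a\|_{L^2}$. This identifies the first two groups.

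Exact forms have finite codimension among closed $L^2$ forms, so they make up a closed subspace. Its orthogonal complement there consists of the closed forms $\eta$ for which $*\eta$ is also closed. Hence the space $\mathcal{H}^+$ of closed self-dual $L^2$ forms has dimension $b^+(M)$. It is the orthogonal complement of the closed range of $d^+$ in the $L^2$ theory.

It remains to see that a closed $L^2$ form whose self-dual part lies in $\LL^2$ is itself in $\LL^2$. Together with the de Rham theorem, this gives $\Omega^+=d^+\Omega^1\oplus\mathcal{H}^+$. In a chart, write the form as $db$ with $b\in W^{1,2}$ and $d^*b=0$. Extend the conformal structure to $S^4$, and let $\chi$ be a smooth cut-off function. Then $(d^*\oplus d^+)(\chi b)\in\LL^2$, because $b\in L^4$. By Lemma~\ref{lem:sphere}, $\chi b\in W^1\LL^2$.
\end{proof}

\subsection{Twisted operators}
By a vector bundle $V$ on $M$ we mean the image of an orthogonal projection matrix with entries in $\Omega^0$. Connections have connection forms in $\Omega^1$, so their curvature is in $\Omega^2$. A \emph{gauge fixing} is a bounded operator
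$$h\colon\LL^4(\Lambda^1\otimes V)\to\Omega^0(V)$$
such that $hd_A-1$ is compact. This condition is convex in $h$. It does not depend on the connection $A$, because $\Omega^0\to C^0$ is compact.

\begin{lemma}\label{lem:fredholm}
Gauge fixings exist. For every gauge fixing $h$ and every connection $A$, the operator
$$\D=h\oplus d_A^+\colon\Omega^1(V)\to\Omega^0(V)\oplus\Omega^+(V)$$
is Fredholm.
\end{lemma}

\begin{proof}
By adding a complementary bundle, we may assume that $V$ is trivial. Take finitely many charts with values in $S^4$, and a subordinate partition of unity $\psi_i\in\Omega^0$. Let $\chi_i$ be a smooth cut-off function in the $i$th chart, equal to $1$ on the support of $\psi_i$. Let $h_i=(d^*d)^{-1}d^*$ on the round sphere, and set $h_0=\sum\chi_ih_i\psi_i$. Since $h_id$ is the identity modulo constants, and $\xi\mapsto\xi\,d\psi_i$ is compact with values in $\LL^4$, the operator $h_0$ is a gauge fixing.

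For $a\in\Omega^1$, the form $b_i=\psi_ia-dh_i\psi_ia$ is coclosed and $db_i\in\LL^2$. Thus $a \mapsto b_i$ is bounded with values in $W^1\LL^2$. The identity
$$a-dh_0a=\sum\chi_ib_i-\sum(h_i\psi_ia)\,d\chi_i$$
shows that $\K=\Omega^1\cap\ker h_0$ embeds compactly in $\LL^4$.

Since $h_0d_A$ is Fredholm, so is the map $\Omega^0\oplus\K\to\Omega^1$ given by $(\xi,z)\mapsto d_A\xi+z$. For $A=0$, this and Lemma~\ref{lem:hodge} show that $d^+|_\K$ is Fredholm. For general $A$, the composition of this map with $\D$ is
$$\begin{pmatrix} hd_A & h|_\K\\ F_A^+ & d^+|_\K+(A\wedge\cdot)^+\end{pmatrix}.$$
The operators $F_A^+\colon \Omega^0\to\Omega^+$ and $(A\wedge\cdot)^+\colon\K\to\Omega^+$ are compact. Modulo compact operators the matrix is therefore triangular, with Fredholm diagonal entries.
\end{proof}

For smooth data we can take $h=(1+d_A^*d_A)^{-1}d_A^*$. By elliptic regularity, $\D$ then has the same index as the classical operator $d_A^*\oplus d_A^+$.

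Now let $P$ be a compact space over $B$, and let $M_P$ be either $P\times X$ or $\Sigma_P$. The transition functions are locally constant, so the spaces of fiberwise forms are Banach bundles over $P$. Every real vector bundle on $M_P$ is isomorphic to one given by a continuous family of projections with entries in $\Omega^0$, and this structure is unique up to isomorphism. Continuous families of conformal structures, connections and gauge fixings exist, and are unique up to homotopy. The operators $\D$ thus define a map
$$\ind\colon KO(M_P)\to KO(P),$$
which is natural in $P$ and $KO(P)$-linear. We denote it by $\ind_X$ or $\ind_\Sigma$, according to the case.

For the trivial line bundle, Lemma~\ref{lem:hodge} gives
\begin{equation}\label{eq:trivial}
\ind_X(1)=-\tfrac12\bigl(\chi(X)+\sigma(X)\bigr),\qquad \ind_\Sigma(1)=-1.
\end{equation}
To check the second formula in $KO(P)$, take $h$ to be a convex combination of the operators $(d^*d)^{-1}d^*$ from flat trivializations. Then $\D$ is injective, and the constant functions are a complement to its image.

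\begin{lemma}[Excision]\label{lem:excision}
The maps $\ind_X$ and $\ind_\Sigma$ agree on classes with compact support in $U_P$.
\end{lemma}

\begin{proof}
Write the class as $V-\R^n$, where $V$ and a connection $A$ on it are trivial outside a compact set $C\subset U_P$. Choose a continuous family of functions $\theta\in\Omega^0$, with compact support in $U_P$, equal to $\pi/2$ near $C$. Choose the conformal structures to agree on the support of $\theta$. In each fiber, the formula
$$(a,a')\mapsto(a\cos\theta+a'\sin\theta,\ -a\sin\theta+a'\cos\theta)$$
identifies the forms on $S^4\sqcup X$ with values in $V\sqcup\R^n$ and those with values in $\R^n\sqcup V$. It carries $d_A\oplus d$ to $\nabla_1$, where
$$\nabla_t=(d\oplus d_A)+t\,d\theta\wedge J,$$
and $J$ exchanges the two components, with a sign, over the support of $d\theta$. It also carries gauge fixings to gauge fixings.

The new term in $\nabla_t$ is bounded as a map $\Omega^0\to\Omega^1$, $C^0\to\LL^4$ and $\LL^4\to\LL^2$. Moreover, $\nabla_t^2=F_A$. The proof of Lemma~\ref{lem:fredholm} uses nothing else about the connection, so it applies to each $\nabla_t$. We deform $t$ to $0$, and then deform the gauge fixing linearly to one that preserves the two components. This yields $\ind_\Sigma(V)+\ind_X(\R^n)=\ind_\Sigma(\R^n)+\ind_X(V)$.
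\end{proof}

\subsection{The index of the adjoint bundle}
For a real virtual bundle $\V$, let $\ph(\V)$ be the Chern character of its complexification. Its term of degree four is $p_1(\V)$. We call $\V$ spin if $w_1(\V)=w_2(\V)=0$.

\begin{lemma}\label{lem:indexX}
Let $P$ be a finite complex and $\V\in KO(P\times X)$. Then
$$\ph(\ind_X\V)=-2\,\ph(\V)/[X]-\tfrac12\bigl(\chi(X)+\sigma(X)\bigr)\ph(\V|_{P\times\pt}).$$
If $\V$ is spin, then so is $\ind_X\V$.
\end{lemma}

\begin{proof}
The map $\ind_X$ is defined for all finite complexes $P$, without reference to $B$. Any natural, $KO(P)$-linear map $KO(P\times X)\to KO(P)$ is the slant product with a class in $KO_0(X)$; compare \cite{Atiyah}. To find the class, take $P$ to be a Spanier-Whitehead dual of $X_+$, and apply the map to the pull-back of a Bott class under the duality pairing. After multiplication by a Bott class, every element of any $KO(P\times X)$ is obtained from this universal one by a product with a class on a parameter space, followed by a pull-back. So the map is determined by this value.

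The groups $KO_{-j}(\pt)$ vanish for $j=1,2,3$, and $KO_{-4}(\pt)=\Z$. By the Atiyah-Hirzebruch spectral sequence, $KO_0(X)$ modulo the class of a point embeds in $H_4(X;\Z)$. Up to multiples of the point, a class is therefore determined by its value on one virtual bundle $V$ that is supported in a small ball and has $p_1(V)\neq0$. By Lemma~\ref{lem:excision} and the index theorem on the round sphere, $\ind_X(V)=-2p_1(V)[X]$.

There is a closed, smooth, spin $4$-manifold $X_0$ with a map $g\colon X_0\to X$ of degree one. Indeed, $X$ becomes smoothable after adding copies of $S^2\times S^2$ and, if necessary, the $E_8$-manifold \cite[8.6 and 10.2]{FQ}. Let $D_0$ be the Dirac operator of $X_0$, viewed as a real operator. Its index with coefficients in $g^*V$ is $2p_1(V)[X]$. It follows that there is an integer $m$ such that, for all $P$ and $\V$,
$$\ind_X\V=-\ind(D_0\otimes g^*\V)+m\cdot\V|_{P\times\pt}.$$
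The first term on the right is quaternionic, and hence spin. This proves the second claim. The index theorem for smooth families now gives the first claim, except for the value of the coefficient of $\ph(\V|_{P\times\pt})$. That value is determined by \eqref{eq:trivial}.
\end{proof}

\begin{proposition}\label{prop:key}
Let $P$ be a finite complex over $B$, and let $\E$ be an $\su(3)$-bundle of charge one on $\Sigma_P$. Then $T=\ind_\Sigma(\ad\E)$ is a spin virtual bundle of rank $4$, and
$$p_1(T)=3\sigma(X)\,f^*\omega \ \in H^4(P;\Q).$$
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:transplant}. Set $\V=\ad\E'-\ad W$. By Lemma~\ref{lem:excision} and \eqref{eq:trivial},
$$T=\ind_X(\V)-\ad W.$$
Since $\su(3)$ is simply connected, adjoint bundles are spin. By Lemma~\ref{lem:indexX}, $T$ is spin.

An $\su(3)$-bundle $E$ has $\operatorname{ch}(E)=3-c_2+\frac12c_3+\frac1{12}c_2^2+\cdots$. Hence
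$$\ph(\ad E)=\operatorname{ch}(E)\operatorname{ch}(\bar E)-1=8-6c_2+\tfrac32c_2^2+\cdots.$$
By \eqref{eq:c2}, we get $\ph(\V)=-6\Delta+\frac32(\Delta^2+2\Delta w)+\cdots$. Now apply Lemma~\ref{lem:indexX} and \eqref{eq:delta}. The rank of $T$ is $12-8=4$, and
\begin{align*}
p_1(T)&=-3\bigl(\chi(X)f^*\omega+2w\bigr)+3\bigl(\chi(X)+\sigma(X)\bigr)f^*\omega+6w\\
&=3\sigma(X)f^*\omega.\qedhere
\end{align*}
\end{proof}

\begin{remark}
For $\su(2)$ we have $\ph(\ad E)=3-4c_2+\frac43c_2^2+\cdots$, and the same computation gives
$$p_1(T)=\bigl(2\sigma(X)-\tfrac23\chi(X)\bigr)f^*\omega-\tfrac43w.$$
If $X$ is smooth and $P=X$ parametrizes Donaldson's collar, then $W$ is the positive spinor bundle and $w=-\frac14(2\chi+3\sigma)\omega$. We recover $p_1(T)=p_1(X)$, as we should. Without a collar theorem, $w$ is unknown.
\end{remark}

\section{Instantons on the fibers}\label{sec:gauge}

In this section we construct a closed smooth $4$-manifold whose stable tangent bundle is the index bundle of Proposition~\ref{prop:key}.

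Here is an outline. After passing to a circle bundle, the instantons on the fibers of $\Sigma$ form a family of five-dimensional moduli spaces over $B$. Taking the center of mass of the energy density gives a proper map from this family to the open disk bundle bounded by $\Sigma$. The degree of this map can be read off from a round fiber. Finally, we cut the family down to dimension four with the map $\kappa$ from Lemma~\ref{lem:kappa}.

\subsection{The configuration space}
Choose conformal structures on the fibers of $\Sigma$ that depend smoothly on $b\in B$ in flat trivializations. We arrange that they are round, in some flat trivialization, over a closed ball $B_0$ in the interior of $B$.

Let $E$ be a smooth $\su(3)$-bundle on $S^4$ with $c_2=1$. Let $\A$ be the affine space of connections of class $\Omega^1$, and $\G$ the Banach Lie group of gauge transformations of class $\Omega^0$. The action of $\G$ on $\A$ is smooth. It preserves the metric $\|A-A'\|_{\LL^4}+\|F_A-F_{A'}\|_{\LL^2}$, which induces the topology of $\A$. The action is also proper. Indeed, suppose that $A_n$ and $A_n'=u_n\cdot A_n$ converge. The equation $du_n=u_nA_n-A_n'u_n$ shows that a subsequence of $u_n$ converges, first in $C^0$ and then in $\Omega^0$. By Lemma~\ref{lem:fredholm}, the image of $d_A\colon\Omega^0\to\Omega^1$ is closed and complemented. The inverse function theorem therefore provides slices, as in \cite[Section 4.2]{DK}.

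The parallel endomorphisms of a connection form a finite dimensional $*$-algebra, which splits $E$ into irreducible summands. These cannot all be line bundles, since $c_2\neq0$. Thus the stabilizer of a connection is either the center $\Z/3$, or the circle $\{\operatorname{diag}(z,z,z^{-2})\}$ associated to a splitting into bundles of ranks two and one.

Every element of $\Gamma$ lifts to an automorphism of $E$ of class $\Omega^0$, since we can approximate a continuous lift. Let $\tilde B$ be the universal cover of $B$. Let $\tilde\G$ be the group of pairs consisting of an element of $\pi_1(B)$ and a lift of its holonomy to $E$. This is an extension of the discrete group $\pi_1(B)$ by $\G$. By Lemma~\ref{lem:invariant}, it acts smoothly on
$$\Conf=\tilde B\times\A.$$
This action is again proper, with slices, and has the stabilizers listed above.

\begin{lemma}\label{lem:circle}
There is a $\tilde\G$-equivariant principal circle bundle $\hat\Conf\to\Conf$, of class $C^1$, on whose total space $\tilde\G$ acts freely.
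\end{lemma}

\begin{proof}
Let $P$ be a CW model for the Borel construction of $\Conf$. It maps to $B$, and $\Sigma_P$ carries a tautological bundle $\E$ of charge one. By Lemma~\ref{lem:c3}, the fiber integral of $c_3(\E)$ equals $2\ell$ for some $\ell\in H^2_{\tilde\G}(\Conf;\Z)$.

Separable reflexive Banach spaces admit $C^1$ partitions of unity \cite{DGZ}. Using these in the slices, and averaging over the compact stabilizers, we see that the sheaf of real $C^1$ functions has no equivariant cohomology in positive degrees. By the exponential sequence, $\ell$ is the Chern class of an equivariant circle bundle $\hat\Conf$. (For compact groups this is the theorem of Hattori and Yoshida \cite{HY}.)

A stabilizer $H$ acts on the fiber of $\hat\Conf$ by the character with Chern class $\ell|_{BH}$. Let $u$ be the standard generator of $H^2(BH;\Z)$. If $H$ is a circle, then on $BH\times S^4$ we have
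$$c(\E)=\bigl((1+u)^2+\iota\bigr)(1-2u).$$
So $2\ell=-2u$, and $\ell=-u$. If $H=\Z/3$, then $c_3(\E)=u^3+u\iota$, so $2\ell=u$. In both cases the character is injective.
\end{proof}

The quotient $\B=\hat\Conf/\tilde\G$ is a $C^1$ Banach manifold over $B$. Since the action is free, $\Sigma_\B$ carries a universal bundle $\E$ of charge one, with fiberwise connections. The self-dual curvature $F_A^+$ is a $C^1$ section of a Banach bundle over $\B$. We denote its zero set by $\M$.

\subsection{Compactness}
To a point of $\B$ we associate the probability measure $e(A)$ on the corresponding fiber of $\Sigma$, obtained by normalizing the conformally invariant density $|F_A|^2$. It depends continuously on the point. On $\M$, it equals the Chern-Weil form $\frac1{8\pi^2}\operatorname{tr}(F_A\wedge F_A)$. Here we use that the Chern-Weil formula holds on $\A$, by density of smooth connections.

\begin{proposition}\label{prop:compact}
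Every sequence in $\M$ has a subsequence that either converges, or along which $e(A_n)$ converges weakly to a Dirac mass.
\end{proposition}

\begin{proof}
We follow \cite{DS} and \cite[Section 4.4]{DK}. We may work in one flat trivialization, and assume that the points of $B$ converge. The conformal structures then converge in $L^\infty$. We may also assume that $e(A_n)$ converges weakly to a probability measure $\nu$.

First, let $A$ be a solution with $\|F_A\|_{L^2}\leq\eps$ on a ball, which we rescale to unit size. Uhlenbeck's theorem \cite{Uhlenbeck}, \cite[Theorem 2.3.7]{DK} states that, for small $\eps$, a smooth connection with this bound has a Coulomb gauge in which its $W^{1,2}$ norm is at most $C\|F\|_{L^2}$. We apply it to smooth approximations of $A$ and take a weak limit. This gives a gauge transformation $u\in W^{1,4}$ such that $A'=u\cdot A$ is in Coulomb gauge, with $\|A'\|_{W^{1,2}}\leq C\eps$.

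Fix $p>2$ close to $2$. Extend the conformal structure from the ball to $S^4$, and extend $A'$ by zero as an $L^4$ form. By Lemma~\ref{lem:sphere}, if $\eps$ is small then
$$L=d^*\oplus\bigl(d^++(A'\wedge\cdot)^+\bigr)$$
is invertible on both $W^{1,2}$ and $W^{1,p}$. For a smooth cut-off function $\chi$ supported in the ball, the equation gives $\|L(\chi A')\|_{L^4}\leq C\|A'\|_{L^4}$. Therefore,
\begin{equation}\label{eq:epsreg}
\|\chi A'\|_{W^{1,p}}\leq C\|F_A\|_{L^2}.
\end{equation}
The equation $du=uA-A'u$ now shows that $u$ is locally of class $\Omega^0$.

Suppose that $\nu$ has no atoms. Then \eqref{eq:epsreg} applies to $A_n$, for large $n$, on a fixed finite cover by balls. After passing to a subsequence, the local connection forms converge in $L^{2p}$. By the equation and Lemma~\ref{lem:sphere}, they converge locally in $W^{1,p}$. The transition functions then subconverge in $W^{2,p}$, and the usual patching argument \cite{Uhlenbeck} gives convergence in $\A/\G$. Since $\hat\Conf \to \Conf$ has compact fibers, a subsequence converges in $\M$.

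Suppose instead that $\nu$ has an atom at $x$. We use the cut-off argument of Sedlacek \cite{Sedlacek}. Given $\delta>0$, choose $\rho$ so that the punctured ball of radius $4\rho$ around $x$ has measure less than $\delta$. The annulus with radii $\rho$ and $2\rho$ is simply connected. For large $n$, the gauges from \eqref{eq:epsreg} can therefore be patched to a single gauge on this annulus, in which $\|A_n\|_{L^4}\leq C\delta^{1/2}$; compare \cite[Proposition 4.4.10]{DK}. By scale invariance, $C$ does not depend on $\rho$. Cut off the connection form in this gauge. We obtain a connection on some bundle over $S^4$ that equals $A_n$ inside the annulus and is trivial outside it. Its Chern-Weil integral is an integer, and equals $\nu(\{x\})+O(\delta)$. Since $\delta$ was arbitrary, $\nu(\{x\})$ is a positive integer. Hence $\nu$ is the Dirac mass at $x$.
\end{proof}

Let $C\Sigma\to B$ be the fiberwise cone on $\Sigma$. It is a bundle of closed $5$-disks, with $\Sigma$ as its sphere bundle. Consider also the bundle of probability measures on the fibers of $\Sigma$, which is a compact metrizable space. We define a continuous fiberwise map from this space to $C\Sigma$ as follows. A Dirac mass is sent to its support. Over $B_0$, a measure is sent to its barycenter in the unit disk of $\R^5$. We extend from this closed subset by Tietze's theorem, one trivialization at a time. After shrinking the extension radially, we may assume that only Dirac masses are sent to $\Sigma$. Composing with $e$, we obtain
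$$\zeta\colon\B\to C\Sigma\setminus\Sigma.$$
By Proposition~\ref{prop:compact}, the restriction of $\zeta$ to $\M$ is proper.

\begin{lemma}\label{lem:round}
Over $B_0$, the space $\M$ is cut out transversely, and $\zeta$ maps it homeomorphically onto $C\Sigma\setminus\Sigma$.
\end{lemma}

\begin{proof}
For the round structure, solutions are smooth up to gauge. We use three results of Atiyah, Hitchin and Singer \cite[Sections 6, 8 and 9]{AHS} about the round $S^4$. The operator $d_A^+$ is surjective for every instanton. There are no irreducible $\su(3)$ instantons of charge one. Lastly, the $\su(2)$ instantons of charge one form a single orbit of the conformal group, an open $5$-ball, whose center has uniform energy density.

Anti-self-dual connections on line bundles over $S^4$ are trivial. Thus every solution is the sum of an $\su(2)$ instanton and a trivial connection. Its stabilizer acts simply transitively on the fiber of $\hat\Conf$, so each fiber of $\M$ over $B_0$ is the open $5$-ball. On this ball $\zeta$ is $\operatorname{SO}(5)$-equivariant. Along a ray from the center, the uniform measure is pushed forward by the gradient flow of a height function. Its barycenter therefore moves strictly monotonically from the origin to the boundary.
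\end{proof}

\subsection{A smooth four-manifold}

\begin{proposition}\label{prop:Q}
There is a closed, oriented, smooth $4$-manifold $Q$, with a map to $\B$, such that $f\colon Q\to X$ has degree one and $TQ$ is stably isomorphic to $\ind_\Sigma(\ad\E)$.
\end{proposition}

\begin{proof}
Let $R$ be the interior of $C\Sigma$, a connected, oriented topological manifold of dimension $N+5$. Suspending $\kappa$ in the radial direction gives a compactly supported map $\Psi\colon R\to S^{N+1}$. By Lemma~\ref{lem:kappa},
\begin{equation}\label{eq:Psi}
f_*\bigl([R]\cap\Psi^*\iota\bigr)=\pm[X].
\end{equation}
Choose a connected open set $R'$, with compact closure in $R$, that contains the support of $\Psi$ and a closed $(N+5)$-ball $R_0$ lying over the interior of $B_0$. The set $K=\M\cap\zeta^{-1}(\overline{R'})$ is compact.

By Lemma~\ref{lem:fredholm}, the section $F^+$ is Fredholm along $\M$. Choose $C^1$ sections $\eta_1,\dots,\eta_n$ that span the cokernel of its derivative at each point of $K$. Near $K = K\times\{0\}$, the set
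$$\T=\Bigl\{(z,t)\in\B\times\R^n \ \Big|\ F^+(z)=\sum t_i\eta_i(z)\Bigr\}$$
is a finite dimensional $C^1$ manifold. We give it a compatible smooth structure.

Let us identify its tangent bundle. Along $K$, this is the middle cohomology of a complex of Banach bundles
$$\Omega^0(\ad\E)\longrightarrow\Omega^1(\ad\E)\oplus TB\oplus\R\oplus\R^n\longrightarrow\Omega^+(\ad\E).$$
The summand $\R$ is tangent to the fibers of $\hat\Conf$. The first map is injective and the second is surjective. Up to sign and terms of finite rank, they are $d_A$ and $d_A^+$. The first map has a left inverse that differs from a gauge fixing by a compact operator, and by convexity we can choose it continuously over $K$. The sum of this left inverse and the second map is surjective, with kernel $T\T$. It is also a compact perturbation of $\D$, extended by zero on the extra summands. Since $B$ is stably parallelizable, we get
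\begin{equation}\label{eq:tangent}
T\T=\ind_\Sigma(\ad\E)+\R^{N+1+n}
\end{equation}
in $KO(K)$. The same equality then holds on a neighborhood $\T'$ of $K$, which we take to be a compact submanifold of codimension zero. By Proposition~\ref{prop:key}, $\T'$ has dimension $N+5+n$ and is orientable. We fix an orientation.

The projection $t\colon\T'\to\R^n$ does not vanish on the compact set $\del\T'\cap\zeta^{-1}(\overline{R'})$. Let $t'$ be a smooth map, $C^1$-close to $t$, that has $0$ as a regular value. Then
$$\M'=(t')^{-1}(0)\cap\zeta^{-1}(R')$$
is an oriented smooth $(N+5)$-manifold without boundary, and $\zeta\colon\M'\to R'$ is proper. We compute the degree of this map over the interior of $R_0$. By Lemma~\ref{lem:round}, $t$ is a submersion along the part of its zero set that lies over $R_0$. The linear homotopy from $t$ to $t'$ thus gives a proper cobordism there between $\M$ and $\M'$. By the same lemma, the degree is $\pm1$.

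Finally, approximate $\Psi\circ\zeta\colon\M'\to S^{N+1}$ by a compactly supported smooth map. Let $Q$ be the preimage of a regular value other than the basepoint. This is a closed, oriented $4$-manifold with trivial normal bundle in $\T'$, so \eqref{eq:tangent} identifies its stable tangent bundle. We have $\zeta_*[Q]=\pm[R]\cap\Psi^*\iota$. Since $\zeta$ is a map over $B$, \eqref{eq:Psi} gives $f_*[Q]=\pm[X]$. We orient $Q$ to make the sign positive.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is connected. Let $Q$ be the manifold from Proposition~\ref{prop:Q}. By Proposition~\ref{prop:key}, $Q$ is spin and $p_1(Q)=3\sigma(X)f^*\omega$. Hirzebruch's signature theorem gives $\sigma(Q)=\sigma(X)$. Since $Q$ is smooth, Rokhlin's theorem shows that this number is divisible by $16$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mu}]
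Let $W'$ be a smooth spin $4$-manifold with boundary $(Y,\mathfrak{s})$. Then $W\cup_Y(-W')$ is closed, spin and quasiconformal. By Theorem~\ref{thm:main} and the additivity of the signature, $\sigma(W)\equiv\sigma(W')\pmod{16}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cs}]
The group $H_3(X_0;\Z)$ is generated by closed, connected, oriented smooth hypersurfaces $Y$. A tubular neighborhood $Y\times\R$ is spin. It has two smooth structures, the given one and the one pulled back by $h$, and they define the same quasiconformal structure. Choose a closed hypersurface $Y'\subset Y\times(2,3)$ that separates the two ends and is smooth for the second structure. Cap off the region between $Y\times\{-1\}$ and $Y'$ with smooth spin manifolds. The result is a closed, spin, quasiconformal manifold $Z$.

The manifold $Z$ is covered by two smooth open sets that overlap in $Y\times(0,1)$. The difference class of the two structures on the overlap is the restriction of $\cs(h)$. By the Mayer-Vietoris sequence, $\ks(Z)=\langle\cs(h),[Y]\rangle$. This vanishes by Theorem~\ref{thm:main}. If $H_1(X_0;\Z)$ has no $2$-torsion, then neither does $H_2(X_0;\Z)$, so every class in $H_3(X_0;\Z/2)$ has an integral lift.
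\end{proof}

\section{Further directions}\label{sec:further}

We used the spin condition to construct the circle bundle $\hat\Conf$, and to show that $Q$ is spin. For other manifolds the Kirby-Siebenmann invariant is not determined by the signature, so a further idea is needed. The first test case is Freedman's non-smoothable manifold homotopy equivalent to $\mathbb{CP}^2$. We do not know whether it has a Lipschitz structure. To decide this by our method, one would have to control the Arf invariant of the map $Q\to X$ over a characteristic surface.

Another question concerns homology cobordism. One can define a quasiconformal version of the homology cobordism group $\theta^H_3$, which is a quotient of the usual one. Corollary~\ref{cor:mu} says that the Rokhlin homomorphism descends to this quotient. It would be interesting to know whether its integer lift $\beta$ from \cite{Manolescu} does too. In the same spirit, one can ask whether Furuta's $10/8$ inequality \cite{Furuta} holds for quasiconformal manifolds. Both $\beta$ and Furuta's inequality come from the Seiberg-Witten equations, and hence from the Dirac operator. Theorem~\ref{thm:main} shows that at least one consequence of the existence of that operator can be recovered from instantons of higher rank.

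\begin{thebibliography}{99}

\bibitem{AF} R. A. Adams and J. J. F. Fournier, \emph{Sobolev spaces}, 2nd ed., Academic Press, 2003.

\bibitem{AMR} S. Akbulut, T. Mrowka and Y. Ruan, \emph{Torsion classes and a universal constraint on Donaldson invariants for odd manifolds}, Trans. Amer. Math. Soc. \textbf{347} (1995), 63--76.

\bibitem{Atiyah} M. F. Atiyah, \emph{Global theory of elliptic operators}, Proc. Internat. Conf. on Functional Analysis and Related Topics (Tokyo, 1969), 21--30.

\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A \textbf{362} (1978), 425--461.

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of operators}, Academic Press, 1988.

\bibitem{Berrick} A. J. Berrick, \emph{Universal groups, binate groups and acyclicity}, Group theory (Singapore, 1987), de Gruyter, 1989, 253--266.

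\bibitem{CST} A. Connes, D. Sullivan and N. Teleman, \emph{Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes}, Topology \textbf{33} (1994), 663--681.

\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, 1993.

\bibitem{Donaldson} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983), 279--315.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{DS} S. K. Donaldson and D. P. Sullivan, \emph{Quasiconformal $4$-manifolds}, Acta Math. \textbf{163} (1989), 181--252.

\bibitem{FQ} M. H. Freedman and F. Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{Furuta} M. Furuta, \emph{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

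\bibitem{GOP} D. Galvin, P. Orson and M. Powell, \emph{Smooth stable isotopy of topologically isotopic surfaces}, arXiv:2606.06299.

\bibitem{GehringExt} F. W. Gehring, \emph{Extension theorems for quasiconformal mappings in $n$-space}, J. Analyse Math. \textbf{19} (1967), 149--169.

\bibitem{GehringLp} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.

\bibitem{HY} A. Hattori and T. Yoshida, \emph{Lifting compact group actions in fiber bundles}, Japan. J. Math. \textbf{2} (1976), 13--25.

\bibitem{IM} T. Iwaniec and G. Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem{Manolescu} C. Manolescu, \emph{Pin(2)-equivariant Seiberg-Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016), 147--176.

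\bibitem{Mather} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology \textbf{10} (1971), 297--298.

\bibitem{Rokhlin} V. A. Rokhlin, \emph{New results in the theory of four-dimensional manifolds}, Dokl. Akad. Nauk SSSR \textbf{84} (1952), 221--224.

\bibitem{Sedlacek} S. Sedlacek, \emph{A direct method for minimizing the Yang-Mills functional over $4$-manifolds}, Comm. Math. Phys. \textbf{86} (1982), 515--527.

\bibitem{SullivanHyp} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, Geometric topology (Athens, Ga., 1977), Academic Press, 1979,  543--555.

\bibitem{SullivanR} D. Sullivan, \emph{Rochlin's theorem, a problem and a conjecture}, available at \url{https://www.math.stonybrook.edu/~dennis/publications/PDF/DS-pub-0141.pdf}.

\bibitem{Teleman} N. Teleman, \emph{The index of signature operators on Lipschitz manifolds}, Publ. Math. IH\'ES \textbf{58} (1983), 39--78.

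\bibitem{Thurston} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

\bibitem{Uhlenbeck} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\end{thebibliography}

\end{document}
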